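\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Reconstruction implies recovery at twice the degree]{Reconstruction on Trees Implies Community Recovery at Twice the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare reconstruction on a Poisson Galton-Watson tree with community recovery in the sparse stochastic block model, for an arbitrary reversible channel whose alphabet may grow with the number of vertices \(n\). We prove that the accuracy attainable from the noiseless boundary of the tree of mean degree \(d\) is attainable in the block model of average degree \(2d\), with only a vanishing fraction of the labels revealed. For every fixed channel, and with no labels revealed, the information-theoretic threshold of the block model lies between the reconstruction threshold of the tree and twice that threshold. Neither bound can be improved. The proofs rest on a finite-size theorem: the conditional entropy per vertex of the block model converges at a polynomial rate, uniformly in the connectivity matrix. For the Potts channel, our results allow up to \(n^{1/2-\beta}\) labels for any \(\beta>0\).
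\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the broadcast process on a tree, the root receives a random label from an alphabet \([q]\), and each vertex passes its label to its children through a Markov channel \(M\). On the Galton-Watson tree with \(\mathrm{Poisson}(d)\) offspring, this process describes the neighborhood of a typical vertex in a sparse stochastic block model (SBM) of average degree \(d\). Much of the interest in reconstructing the root from a distant boundary comes from this fact.

The correspondence readily yields impossibility results. Revealing the labels on the boundary of a neighborhood can only help, so the graph is at least as hard as the tree. The converse fails at equal degrees, because nobody supplies the boundary in the graph. Robust reconstruction shows, for some channels, that a noisy boundary is as good as the true one. The noisy boundary must still come from an initial estimate, however, and below the Kesten-Stigum bound there has been no general way to obtain one from the tree. Large alphabets are where reconstruction extends furthest below that bound. This leads to the following question.
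\begin{center}
\begin{minipage}{0.82\textwidth}
\itshape
Suppose that the root of the tree can be estimated from its true boundary. How many more edges does the block model need to reach the same accuracy without a boundary, and does the answer depend on the channel or on the size of the alphabet?
\end{minipage}
\end{center}

Twice as many edges always suffice, and no smaller factor does. Our main results, Theorems~\ref{thm:accuracy} and~\ref{thm:link} and Corollary~\ref{cor:threshold}, may be summarized as follows.

\begin{thm}[Informal]
Let \(M\) be any reversible channel, possibly depending on \(n\), whose likelihood ratios stay polynomially below \(\sqrt n\). Suppose that \(d\) and \(\log q\) grow subpolynomially. With a vanishing fraction of its labels revealed, the SBM of degree \(d\) attains the Bayes-optimal accuracy of the tree of degree \(d/2\). For a fixed channel, and with no labels revealed, the reconstruction threshold \(d_T\) and the weak recovery threshold \(d_G\) satisfy
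\[d_T\le d_G\le 2d_T.\]
Both constants are best possible.
\end{thm}

The factor two has a simple origin. We show that the entropy of the labels is essentially unchanged if the vertices are arranged in a ring of layers, with edges only between consecutive layers. Revealing one layer of a long ring costs almost nothing per vertex. It also gives every vertex a true boundary, which is reached through the half of the edges that point toward that layer.

\subsection{Related Work}

Let \(\lambda\) be the nontrivial eigenvalue of the Potts channel. With two labels, both thresholds equal the Kesten-Stigum (KS) bound \(1/\lambda^2\)~\cite{EKPS00,Mas14,MNS15,MNS18}. The same is true for three and four labels at large degree~\cite{MSS23}. Recent preprints remove the degree restriction on the tree for three labels and for four ferromagnetic labels~\cite{OAI3,OAI4}. With five or more labels, the KS bound is not sharp on the tree~\cite{Sly11,MSS23}. In statistical physics, \(d_T\) and \(d_G\) correspond to the clustering and condensation transitions, which differ in general~\cite{MM06,KMRSZ07,DKMZ11}. The inequality \(d_T\le d_G\) follows from a known local argument~\cite{MNS15,MSS23}.

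Upper bounds on \(d_G\) below the KS bound have been proved model by model. Abbe and Sandon~\cite{AS18} and Banks, Moore, Neeman, and Netrapalli~\cite{BMNN16} search exhaustively over partitions in the symmetric SBM. Coja-Oghlan, Krzakala, Perkins, and Zdeborov\'a~\cite{CKPZ18} give an exact variational formula for fixed \(q\), under a convexity hypothesis that covers the disassortative symmetric model. For proper colorings, separate computations of the two thresholds~\cite{Sly09,BMNN16} show that their ratio tends to two. We know of no earlier bound on \(d_G/d_T\) that holds for all channels.

Accuracy has been transferred from the tree to the graph through robust reconstruction. This was done above the KS bound for two labels~\cite{MNS16,YP24}, and sufficiently far above it for the Potts channel~\cite{GP23}. Our starting point is the work of Lee~\cite{Lee26}. For the Potts channel with \(q\to\infty\), it shows that noisy and noiseless boundaries have the same positive limiting accuracy whenever \(d\lambda>1\). Lee observes that this threshold has the same order as the one in the SBM with many communities. There, Chin, Mossel, Sohn, and Wein~\cite{CMSW25} prove recovery for \(d\lambda>14\) and impossibility for \(d\lambda<1\). We show that such agreement does not depend on the Potts structure.

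The mutual information per vertex of a sparse SBM is known to converge under convexity hypotheses~\cite{AM15,CKPZ18} or when belief propagation has a unique fixed point~\cite{YP24,GP23}. Dominguez and Mourrat~\cite{DM24} study the nonconvex case with convergence as an assumption. Theorem~\ref{thm:finite} proves convergence without any of these conditions, at a rate that allows \(q\) to grow.

Several of our tools are borrowed. A ring with a revealed layer is an instance of spatial coupling~\cite{KRU11}. Its use as a proof technique is due to Giurgiu, Macris, and Urbanke~\cite{GMU16}; see also~\cite{BDMKZ18}. Those works compare the coupled and uncoupled systems by an interpolation in the style of~\cite{GT02}, with a sign supplied by convexity. Removing correlations by revealing a few labels comes from~\cite{Mon08,RT12,CKPZ18}. In place of convexity, we use Marton's coupling~\cite{Mar86} and the continuity of entropy under such couplings (compare~\cite{PW16}).

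\subsection{Main Results}

Logarithms are natural, and \(\phi(t):=t\log t\).

\begin{defin}[Kernel]
A \emph{kernel} on \([q]\), \(q\ge2\), consists of a positive probability vector \(\pi\) and a symmetric nonnegative \(q\times q\) matrix \(K\) with \(K\pi=\one\). Its channel is \(M(x,y):=K(x,y)\pi(y)\). We write \(\Lambda:=\max_{x,y}K(x,y)\ge1\).
\end{defin}

Every channel that is reversible with respect to \(\pi\) has this form, and zero entries are allowed. The Potts channel has uniform \(\pi\) and \(K(x,y)=1-\lambda+\lambda q\one\{x=y\}\).

\begin{defin}[Broadcast Model]
Take a Galton-Watson tree with \(\mathrm{Poisson}(d)\) offspring. Draw the root label from \(\pi\) and propagate it independently along the edges through \(M\). Let \(X_k\) be the posterior of the root label given the tree and the labels at depth \(k\). This is a reverse martingale, and we write \(X\) for its limit. \emph{Reconstruction} is possible if \(\Pr(X\neq\pi)>0\). With \(X'\) an independent copy of \(X\), define
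\[p_T(d):=\ee\|X\|_\infty\quad\text{and}\quad J_T(d):=\ee\,\phi(X^\top KX').\]
\end{defin}

\begin{defin}[Stochastic Block Model]
Let \(n\ge\max\{2,d\Lambda\}\). Draw \(\sigma_1,\dots,\sigma_n\) independently from \(\pi\), and put \(K_{uv}:=K(\sigma_u,\sigma_v)\). Given \(\sigma\), the edge indicators \(G_{uv}\) are independent \(\mathrm{Bernoulli}(dK_{uv}/n)\) variables. To \emph{reveal labels at rate \(\theta\)} means to disclose each label independently with probability \(1-e^{-\theta}\). Define
\begin{align*}
p_G(n,d,\theta)&:=\ee\max_x\Pr(\sigma_1=x\mid G\text{ and the labels revealed at rate }\theta),\\
J_G(n,d)&:=\ee\,\phi\big(\ee[K_{12}\mid\text{all edge indicators except }G_{12}]\big).
\end{align*}
\end{defin}

Thus \(p_T\) and \(p_G\) are Bayes-optimal accuracies. Revealed labels are needed in \(p_G\) to break symmetries among the labels. The \emph{link information} \(J_G\) needs none. It measures how well the probability of an edge can be predicted from the rest of the graph. Its counterpart \(J_T\) is positive exactly when reconstruction is possible (Lemma~\ref{lem:positive}).

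We always take \(d\ge1\) in the SBM. Our errors are measured by
\begin{equation}\label{eq:eps}
\ell:=\log(nq),\qquad\delta_n:=\Big(\frac{d\ell\Lambda}{\sqrt n}\Big)^{1/6},\qquad\eps_n:=d\ell\delta_n.
\end{equation}

\begin{assumption}\label{assump}
The alphabet size \(q\), the kernel \((\pi,K)\), the degree \(d\ge1\), and the rate \(\theta\in(0,1]\) may all depend on \(n\). They satisfy \(\eps_n\log q/\theta\to0\) as \(n\to\infty\).
\end{assumption}

The assumption holds with \(\theta=n^{-\beta/7}\) whenever \(\Lambda\le n^{1/2-\beta}\) for some \(\beta>0\) and \(d\log q=n^{o(1)}\). Nothing is required of the spectrum of \(M\) or of its symmetries.

\begin{thm}\label{thm:accuracy}
Under Assumption~\ref{assump},
\[p_G(n,d,\theta)\ge p_T(d/2)-o(1).\]
\end{thm}

The next theorem uses no revealed labels and holds for each \(n\).

\begin{thm}\label{thm:link}
There is an absolute constant \(C\) such that, for every kernel, \(d\ge1\), \(n\ge4d\Lambda\), and \(\gamma\in(0,1)\),
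\[J_T\Big(\frac{d-\gamma}2\Big)-\frac{C\eps_n}\gamma\le J_G(n,d)\le J_T(d+\gamma)+\frac{C\eps_n}\gamma.\]
\end{thm}

Now fix a kernel. For \(S\subset[n]\) and \(x\in[q]\), let
\[c_x(S):=\frac{|\sigma^{-1}(x)\cap S|}n-\frac{|\sigma^{-1}(x)|\,|S|}{n^2}.\]
Following~\cite{BMNN16}, the \emph{overlap} of \(\hat\sigma\in[q]^n\) is the maximum of \(\sum_xc_x(\hat\sigma^{-1}(\varrho(x)))\) over permutations \(\varrho\) of \([q]\). \emph{Weak recovery} is possible if some estimator \(\hat\sigma(G)\) has overlap above a positive constant with probability bounded away from zero as \(n\to\infty\). Let \(d_T\) and \(d_G\) be the infima of the degrees at which reconstruction and weak recovery, respectively, are possible. Both properties are monotone in \(d\), since edges can be deleted at random.

\begin{cor}\label{cor:threshold}
Every kernel satisfies \(d_T\le d_G\le2d_T\). The ratio \(d_G/d_T\) equals one for the Potts kernels with \(q=2\) and \(\lambda\ne0\). It tends to two for proper \(q\)-colorings as \(q\to\infty\).
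\end{cor}

The uniformity in \(q\) comes from the following result. By \emph{side information} we mean \(Z=(Z_1,\dots,Z_n)\), obtained by passing the labels independently through a common channel with at most \(6q\) outputs. Put \(h_n(d,Z):=\frac1nH(\sigma\mid G,Z)\). We omit \(Z\) when there is no side information.

\begin{thm}\label{thm:finite}
For every kernel, every \(d\ge1\), and every side channel, the limit \(h(d,Z):=\lim_{n\to\infty}h_n(d,Z)\) exists. Moreover, for an absolute constant \(C\) and all \(n\ge\max\{2,d\Lambda\}\),
\[|h_n(d,Z)-h(d,Z)|\le C\eps_n.\]
\end{thm}

\begin{rem}
Theorem~\ref{thm:finite} lets us send \(n\to\infty\) first and \(q\to\infty\) afterward. Any formula for the limiting mutual information proved at fixed \(q\), such as that of~\cite{CKPZ18}, remains valid with error \(O(\eps_n)\) when \(q\) grows. Corollary~\ref{cor:threshold} can also be read backward. It turns every impossibility result for the SBM into a non-reconstruction result for the tree at half the degree.
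\end{rem}

\begin{rem}
Our results are information-theoretic, and they do not locate \(d_G\) within \([d_T,2d_T]\). We do not know whether they extend to \(\Lambda\gg\sqrt n\).
\end{rem}

\begin{example}
Take the Potts kernel with \(d\) and \(\lambda\in(0,1)\) fixed, \(d\lambda>2\), and \(q\to\infty\) with \(q\le n^{1/2-\beta}\). By the main theorem of~\cite{Lee26}, \(p_T(d/2)\) converges to the accuracy \(E_\infty^\star>0\) of the continuum broadcast model on the \(\mathrm{Poisson}(d/2)\) tree. Theorem~\ref{thm:accuracy} gives \(p_G(n,d,n^{-\beta/7})\ge E_\infty^\star-o(1)\).
\end{example}

\subsection{Proof Idea}

Divide the vertices into layers indexed by \(\zz_L\), and let the edge density depend on the difference of the layers. The SBM, a disjoint union of \(L\) smaller SBMs, and the ring are all models of this type. If we move edges from one pair of layers to another, the entropy of the labels changes at a rate given by the difference of the two link informations. It therefore suffices to show that all pairs of vertices have nearly the same link information.

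After a few labels are revealed, the link information of \(u\) and \(v\) is close to \(\ee\,\phi(m_u^\top Km_v)\), where \(m_u\) and \(m_v\) are their posteriors. All posteriors have the same law by symmetry. The difficulty is that \(m_u\) and \(m_v\) are computed from the same graph, and we must show that they behave as if they were independent.

To do this, we use the posteriors in the layer of \(v\) to design an experiment that imitates a new edge into that layer. The design can be described with about \(\Lambda^2\) bits, up to smaller factors. Conditioning on so few bits changes only about \(\Lambda\sqrt n\) coordinates of the data, so the experiment has nearly the same entropy on our graph as on an independent one. Section~\ref{sec:estimates} develops the required estimates, and Section~\ref{sec:invariance} carries out the comparison.

Comparing an SBM with two copies of half its size gives an error that is summable over repeated doublings. This proves Theorem~\ref{thm:finite}. We may then replace a given SBM by an arbitrarily large ring with the same kernel. In that ring, the alphabet is fixed and neighborhoods are trees. Section~\ref{sec:ring} analyzes the ring and converts the equality of entropies into statements about link information and accuracy.

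\section{Entropy Estimates for a Layered Block Model}\label{sec:estimates}

\begin{defin}[Layered Model]
Let \(L\) divide \(n\), and split \([n]\) into known layers \(V_i\), \(i\in\zz_L\), of size \(N:=n/L\). A \emph{profile} is an even function \(w:\zz_L\to[0,\infty)\) with \(\sum_iw(i)=L\). The labels are drawn as in the SBM. Distinct vertices \(u\in V_i\) and \(v\in V_j\) are joined with probability \(a_{uv}K_{uv}\), where
\[a_{uv}:=\frac dn\,w(i-j).\]
In this model, we write \(h_n^w(d,Z):=\frac1nH(\sigma\mid G,Z)\).
\end{defin}

The SBM is the case \(w\equiv1\). In this section and the next, \(C\) and the constants in \(O(\cdot)\) depend only on \(L\). Write \(I_0:=\ee\,\phi(K_{12})\). If \(\kappa\) takes values in \([0,\Lambda]\) and has mean one, then \(0\le\ee\,\phi(\kappa)\le\log\Lambda\). Let \(H_2\) denote the binary entropy function.

\subsection{Adding Edges and Revealing Labels}

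The two lemmas of this subsection allow arbitrary finite-valued data \(Y\).

\begin{lem}\label{lem:edge}
Let \(u\ne v\) and \(0<a\le1/(2\Lambda)\). Suppose that \(G_{uv}\sim\mathrm{Bernoulli}(aK_{uv})\) given \((\sigma,Y)\), and put \(\kappa:=\ee[K_{uv}\mid Y]\). Then
\[0\le-\frac\partial{\partial a}H(\sigma\mid Y,G_{uv})-\big(I_0-\ee\,\phi(\kappa)\big)\le2a\Lambda.\]
\end{lem}

\begin{proof}
We have \(H(\sigma\mid Y)-H(\sigma\mid Y,G_{uv})=\ee H_2(a\kappa)-\ee H_2(aK_{uv})\). Also,
\[\partial_aH_2(at)=-\phi(t)-t\log a-g(t),\qquad g(t):=-t\log(1-at).\]
Since \(\ee\kappa=\ee K_{uv}\), the quantity in the statement equals \(\ee g(K_{uv})-\ee g(\kappa)\). On \([0,\Lambda]\), the function \(g\) is convex and \(0\le g(t)\le2a\Lambda t\). Jensen's inequality and \(\ee K_{uv}=1\) finish the proof.
\end{proof}

Let \(Y_\theta\) consist of \(Y\) and the labels revealed at rate \(\theta\). Set
\[\eta(\theta):=\frac1n\sum_uH(\sigma_u\mid Y_\theta).\]
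This function is nonincreasing with values in \([0,\log q]\). Hence, for all \(\theta_0,s>0\),
\begin{equation}\label{eq:eta}
\int_0^{\theta_0}-\eta'(\theta)\,d\theta\le\log q\quad\text{and}\quad\int_0^{\theta_0}\big(\eta(\theta)-\eta(\theta+s)\big)\,d\theta\le s\log q.
\end{equation}

An \emph{experiment} consists of a finite-valued random variable \(A\), called its design, and a channel \(W_A\) from \([q]\) to a finite set. Given the labels, the data, and \(A\), its outcomes \(O_u\sim W_A(\cdot\mid\sigma_u)\) are independent. We write \(O_S:=(O_u)_{u\in S}\).

\begin{lem}\label{lem:pin}
For every \(\theta\ge0\),
\begin{equation}\label{eq:pair}
\sum_{u,v}I(\sigma_u;\sigma_v\mid Y_\theta)=-n\eta'(\theta).
\end{equation}
Consider an experiment whose design is conditionally independent of \(\sigma\) given \(Y_\theta\). Fix \(U\subset[n]\), and let \(S\) contain each vertex of \(U\) with probability \(\bar s:=1-e^{-s}\), independently of everything else. Then
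\begin{equation}\label{eq:tc}
0\le\bar s\sum_{u\in U}H(O_u\mid Y_\theta,A)-H(O_S\mid Y_\theta,A,S)\le sn\big(\eta(\theta)-\eta(\theta+s)\big).
\end{equation}
\end{lem}

\begin{proof}
We obtain \(Y_{\theta+s}\) from \(Y_\theta\) by independently revealing labels at rate \(s\). So, for every function \(F\) of \(\sigma\),
\[\frac d{d\theta}H(F\mid Y_\theta)=-\sum_vI(F;\sigma_v\mid Y_\theta).\]
Taking \(F=\sigma_u\) and summing gives \eqref{eq:pair}. Taking \(F=\sigma\) gives \(\frac d{d\theta}H(\sigma\mid Y_\theta)=-n\eta(\theta)\).

The middle term of \eqref{eq:tc} is the expected relative entropy between the conditional law of \(O_S\) and the product of its marginals. It is therefore nonnegative. Write \(S=S'\cap U\), where \(S'\) contains each vertex of \([n]\) independently with probability \(\bar s\). By data processing, the middle term is at most the corresponding relative entropy for \(\sigma_{S'}\), which does not depend on \(A\). Its expectation is
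\[\bar sn\eta(\theta)-H(\sigma_{S'}\mid Y_\theta,S')=\bar sn\eta(\theta)-n\int_\theta^{\theta+s}\eta(t)\,dt.\]
Now use \(\bar s\le s\) and the monotonicity of \(\eta\).
\end{proof}

\subsection{Experiments Designed from the Data}

From here through Proposition~\ref{prop:invariance}, we write \(\delta:=\delta_n\) and assume that \(\delta\le c_L\), where \(c_L\in(0,1)\) is sufficiently small in terms of \(L\). By \eqref{eq:eps},
\begin{equation}\label{eq:scales}
d\ell\Lambda=\delta^6\sqrt n\quad\text{and}\quad\delta\ge n^{-1/12}.
\end{equation}
In particular, we may assume that \(N\ge2\), \(2dL\Lambda\le n\), \(9\Lambda\ell\le n\), and \(12L\delta\le1\).

We use Chernoff's bound in the following form. A sum of independent \([0,\Lambda]\)-valued variables whose mean is at most \(\mu\) exceeds \(2\mu\) with probability at most \(e^{-\mu/(3\Lambda)}\). Thus \(B(\sigma):=\max_x\frac1n\sum_vK(x,\sigma_v)\) satisfies
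\begin{equation}\label{eq:load}
\Pr(B(\sigma)>2)\le qe^{-n/(3\Lambda)}\le n^{-3}.
\end{equation}

The next lemma shows that an experiment with a short design has nearly the same entropy on the original data as on an independent copy.

\begin{lem}\label{lem:design}
In the layered model, let \(Y\) consist of \(G\), \(Z\), and the labels revealed at some rate \(\theta\). Consider an experiment with at most \(n\) outputs and \(H(A)\le H_0\), where \(H_0\ge1\). Let \(S\subset[n]\) be a random set independent of everything else. Let \((\sigma',Y')\) be a copy of \((\sigma,Y)\) that is independent of \((A,S)\), and let \(O'\) be the outcomes of \(W_A\) on \(\sigma'\). Then
\[\big|H(O_S\mid Y,A,S)-H(O'_S\mid Y',A,S)\big|\le Cd\ell\sqrt{nH_0}.\]
\end{lem}

\begin{proof}
We couple the two systems so that their data differ in few places. Let \(\xi_u\) record \(\sigma_u\), \(Z_u\), and whether \(u\) is revealed. These variables are i.i.d.

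First draw \(A\). For \(u=1,\dots,n\) in turn, draw \((\xi_u,\xi_u')\) from a maximal coupling of two laws: that of \(\xi_u\) given \((A,\xi_1,\dots,\xi_{u-1})\), and the unconditional law of \(\xi_u\). Let \(\Delta:=\{u:\xi_u\ne\xi_u'\}\). Pinsker's inequality, Cauchy-Schwarz, and the chain rule give
\[\ee|\Delta|\le\sqrt{nI(A;\xi)/2}\le\sqrt{nH_0}.\]

Next order the pairs \(e=uv\), and put
\[p_e:=a_{uv}K(\sigma_u,\sigma_v),\qquad p_e':=a_{uv}K(\sigma'_u,\sigma'_v),\qquad\tilde p_e:=\Pr(G_e=1\mid A,\xi,G_{<e}).\]
For each \(e\) in turn, draw \((G_e,G_e')\) from a maximal coupling of \(\mathrm{Bernoulli}(\tilde p_e)\) and \(\mathrm{Bernoulli}(p_e')\). Then \((A,\xi,G)\) has its original law. Also, \((\xi',G')\) has the law of \((\xi,G)\) and is independent of \(A\).

Relative entropy dominates squared Hellinger distance, so the chain rule gives
\[\sum_e\ee\big(\sqrt{\tilde p_e}-\sqrt{p_e}\big)^2\le I(A;G\mid\xi)\le H_0.\]
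Moreover, \(\sum_e\ee\tilde p_e=\sum_e\ee p_e\le dn/2\). By Cauchy-Schwarz, \(\sum_e\ee|\tilde p_e-p_e|\le\sqrt{2dnH_0}\).

We have \(p_e=p_e'\) unless \(e\) meets \(\Delta\). If \(B(\sigma)\le2\) and \(B(\sigma')\le2\), it follows that \(\sum_e|p_e-p_e'|\le4dL|\Delta|\). Otherwise we bound this sum by \(n^2\) and use \eqref{eq:load}. Altogether,
\[\ee|\Delta|+\ee\sum_e|G_e-G_e'|\le Cd\sqrt{nH_0}.\]
Finally, use the same \(S\) in both systems, and couple the outcomes so that \(O_u=O_u'\) for \(u\notin\Delta\).

Each of \((Y,O_S)\) and \((Y',O'_S)\) is now determined by the other and a list of corrections. A correction either names a pair of vertices, or names a vertex and its new data. There are at most \((nq)^C\) possible corrections. Ending the list with a stop symbol gives a prefix-free code, so the entropy of the list is at most \(C\ell(1+d\sqrt{nH_0})\). Hence
\[\big|H(Y,O_S\mid A,S)-H(Y',O_S'\mid A,S)\big|\le Cd\ell\sqrt{nH_0}.\]
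The same bound holds for \(|H(Y\mid A,S)-H(Y'\mid A,S)|\). Subtracting proves the lemma.
\end{proof}

\section{Invariance of the Entropy Under Layering}\label{sec:invariance}

We now show that all pairs of vertices have nearly the same link information. Fix a profile. Let \(Y=Y_\theta\) consist of \(G\), \(Z\), and the labels revealed at rate \(\theta\). Let \(m_u\) be the posterior of \(\sigma_u\) given \(Y\). For \(u\ne v\), let \(\kappa_{uv}\) be the conditional expectation of \(K_{uv}\) given all of \(Y\) except \(G_{uv}\).

The model is invariant under permutations within layers and cyclic shifts of the layers. Hence all the \(m_u\) have the same law. Let \(m\) and \(m'\) be independent with this law.

\begin{prop}\label{prop:decouple}
If \(\delta\le c_L\), then for all \(u\ne v\),
\[\frac1\delta\int_0^\delta\big|\ee\,\phi(\kappa_{uv})-\ee\,\phi(m^\top Km')\big|\,d\theta\le C\ell\delta.\]
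\end{prop}

\begin{proof}
Suppose that \(u\in V_i\) and \(v\in V_j\). Set
\[r:=\lceil2\Lambda\ell\rceil,\qquad b:=\lceil\Lambda/\delta\rceil,\qquad s:=\delta^3,\qquad\psi(t):=\phi(t)-t\log(er/\delta).\]
Both \(\kappa_{uv}\) and \(m^\top Km'\) have mean one, so we may replace \(\phi\) by \(\psi\) in the claim. We have \(r<n\) and \(\log(er/\delta)\le C\ell\). Treating the interval \([0,1/n]\) separately gives
\begin{equation}\label{eq:modulus}
|\psi(t)|\le C\ell\Lambda\quad\text{and}\quad|\psi(t)-\psi(t')|\le C\ell\big(|t-t'|+1/n\big)\qquad\text{for }t,t'\in[0,\Lambda].
\end{equation}
Below, ``on average'' refers to \(\theta\) uniform on \([0,\delta]\).

\smallskip
\emph{Step 1: passing to the posteriors of single vertices.}
Let \(Y^-\) be \(Y\) without \(G_{uv}\). Splitting according to the value of \(G_{uv}\),
\[\ee\big|\ee[K_{uv}\mid Y]-\kappa_{uv}\big|=2\,\ee\big|\ee[(K_{uv}-\kappa_{uv})G_{uv}\mid Y^-]\big|\le2\Lambda a_{uv}\le C\delta.\]
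By Pinsker's inequality,
\[\ee\big|\ee[K_{uv}\mid Y]-m_u^\top Km_v\big|\le\Lambda\sqrt{I(\sigma_u;\sigma_v\mid Y)}.\]
At least \(N(N-1)\) terms in \eqref{eq:pair} equal \(I(\sigma_u;\sigma_v\mid Y)\). By \eqref{eq:eta} and \eqref{eq:scales}, the right side is therefore at most \(C\Lambda\sqrt{\ell/(\delta n)}\le C\delta\) on average.

Define
\[\Psi:=\frac1{N^2}\sum_{u'\in V_i}\sum_{v'\in V_j}\ee\,\psi(m_{u'}^\top Km_{v'})\quad\text{and}\quad\Psi':=\ee\,\psi(m^\top Km').\]
The terms with \(u'\ne v'\) are all equal, and the others form a fraction at most \(1/N\) of the terms. So \eqref{eq:modulus} gives \(|\ee\,\psi(\kappa_{uv})-\Psi|\le C\ell\delta\) on average. It remains to compare \(\Psi\) with \(\Psi'\).

\smallskip
\emph{Step 2: an experiment that imitates an edge into \(V_j\).}
Given \(Y\), draw \(v_1,\dots,v_r\) independently and uniformly from \(V_j\). For each \(\alpha\in[r]\), draw \(x_{\alpha,1},\dots,x_{\alpha,b}\) independently from \(m_{v_\alpha}\). The design \(A\) is the array of these \(rb\) labels. It is conditionally independent of \(\sigma\) given \(Y\), and
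\begin{equation}\label{eq:H0}
H(A)\le H_0:=rb\ell\le C\Lambda^2\ell^2/\delta.
\end{equation}
Put
\[y_\alpha(x):=\frac1b\sum_{k=1}^bK(x,x_{\alpha,k}).\]
Call \(A\) \emph{balanced} if \(\frac1r\sum_\alpha y_\alpha(x)\le6L\) for every \(x\).

Given \(Y\), the variables \(y_1(x),\dots,y_r(x)\) are independent, lie in \([0,\Lambda]\), and have mean at most \(L\,\ee[B(\sigma)\mid Y]\). By \eqref{eq:load} and Markov's inequality,
\[\Pr\big(\ee[B(\sigma)\mid Y]>3\big)\le\ee(B(\sigma)-2)_+\le n^{-2}.\]
Chernoff's bound now shows that \(A\) is unbalanced with probability at most \(n^{-2}+qe^{-Lr/\Lambda}\le2n^{-2}\).

If \(A\) is balanced, let \(W_A\) output \(\alpha\in[r]\) with probability \(\delta y_\alpha(x)/r\) on input \(x\), and output \(0\) otherwise. This is a channel because \(6L\delta\le1/2\). If \(A\) is unbalanced, let \(W_A\) always output \(0\). Let \(O\), \(Y'\), and \(O'\) be as in Lemma~\ref{lem:design}.

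Suppose that \(A\) is balanced and that the input has law \(\nu\). Put \(t_\alpha:=\nu^\top y_\alpha\) and \(\bar t:=\frac1r\sum_\alpha t_\alpha\le6L\). The entropy of the output is
\begin{equation}\label{eq:output}
-\sum_\alpha\phi(\delta t_\alpha/r)-\phi(1-\delta\bar t)=-\frac\delta r\sum_\alpha\psi(t_\alpha)+O(\delta^2).
\end{equation}

We apply this with \(\nu\) equal to the posterior of a vertex of \(V_i\), given either \(Y\) or \(Y'\). For this computation we take \(Y'\) independent of the entire construction of \(A\). In both cases, condition on \(\nu\), \(Y\), and \(v_\alpha\). Then \(t_\alpha\) is an average of \(b\) independent \([0,\Lambda]\)-valued variables with mean \(t:=\nu^\top Km_{v_\alpha}\). If \(t=0\), then \(t_\alpha=0\). Otherwise, Jensen's inequality and \(\log z\le z-1\) give, under this conditioning,
\[0\le\ee\,\psi(t_\alpha)-\psi(t)=\ee\big[t_\alpha\log(t_\alpha/t)\big]\le\frac{\operatorname{Var}(t_\alpha)}t\le\frac\Lambda b\le\delta.\]
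Now take expectations in \eqref{eq:output}. Unbalanced designs contribute an error of at most \(C\delta\ell\Lambda n^{-2}=O(\delta^2)\). We obtain
\begin{equation}\label{eq:two}
\begin{aligned}
\frac1N\sum_{u'\in V_i}H(O_{u'}\mid Y,A)&=-\delta\Psi+O(\delta^2),\\
\frac1N\sum_{u'\in V_i}H(O'_{u'}\mid Y',A)&=-\delta\Psi'+O(\delta^2).
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: comparing the two runs of the experiment.}
Let \(S\) contain each vertex of \(V_i\) independently with probability \(\bar s=1-e^{-s}\ge s/2\). Inequality \eqref{eq:tc} applies to both systems, with the same function \(\eta\). Combining it with \eqref{eq:two} and Lemma~\ref{lem:design} yields
\[\delta|\Psi-\Psi'|\le C\delta^2+C\big(\eta(\theta)-\eta(\theta+s)\big)+\frac{Cd\ell\sqrt{H_0}}{s\sqrt n}.\]
By \eqref{eq:eta}, the second term is at most \(Cs\ell/\delta=C\ell\delta^2\) on average. By \eqref{eq:H0} and \eqref{eq:scales}, the third is at most
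\[C\ell\,\frac{d\ell\Lambda}{\sqrt n}\,\delta^{-7/2}=C\ell\delta^{5/2}.\]
Thus \(|\Psi-\Psi'|\le C\ell\delta\) on average, as required.
\end{proof}

\begin{prop}\label{prop:invariance}
If \(\delta_n\le c_L\), then for every profile \(w\) and every side channel,
\[|h_n^w(d,Z)-h_n(d,Z)|\le C_L\eps_n,\]
where \(C_L\) depends only on \(L\).
\end{prop}

\begin{proof}
Let \(F(t,\theta):=\frac1nH(\sigma\mid Y_\theta)\) in the model with profile \(1-t+tw\). For \(u\in V_i\) and \(v\in V_j\), the derivative of \(a_{uv}\) in \(t\) is \(\dot a_{uv}=\frac dn(w(i-j)-1)\). Therefore
\[|\dot a_{uv}|\le\frac{dL}n\quad\text{and}\quad\sum_{u<v}\dot a_{uv}=-\frac d2\big(w(0)-1\big).\]
For \(0<t<1\), Lemma~\ref{lem:edge} gives
\[-\partial_tF=\frac1n\sum_{u<v}\dot a_{uv}\big(I_0-\ee\,\phi(\kappa_{uv})\big)+O(d^2\Lambda/n).\]
Replace each \(\ee\,\phi(\kappa_{uv})\) by \(\ee\,\phi(m^\top Km')\). By Proposition~\ref{prop:decouple}, the resulting error is at most \(Cd\ell\delta\) on average over \(\theta\in[0,\delta]\). After the replacement, the bracket does not depend on the pair, so the first term is \(O(d\ell/n)\). Using \eqref{eq:scales} and integrating over \(t\),
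\[\frac1\delta\int_0^\delta|F(1,\theta)-F(0,\theta)|\,d\theta\le Cd\ell\delta.\]
Finally, \(|F(t,\theta)-F(t,0)|\le\theta\log q\le\ell\delta\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The layered model on \(Ln\) vertices with profile \(w=L\one_{\{0\}}\) consists of \(L\) independent copies of the SBM on \(n\) vertices. Hence
\begin{equation}\label{eq:copies}
|h_{Ln}(d,Z)-h_n(d,Z)|\le C_L\eps_{Ln}\quad\text{whenever }\delta_{Ln}\le c_L.
\end{equation}
Since \(\log(2^jnq)\le(1+j)\log(nq)\), we have
\[\delta_{2^jn}\le2\delta_n\quad\text{and}\quad\eps_{2^jn}\le(1+j)^{7/6}2^{-j/12}\eps_n.\]

Suppose that \(\delta_n\le c_2/2\). Summing \eqref{eq:copies} with \(L=2\) shows that \(h_{2^jn}(d,Z)\) converges as \(j\to\infty\). Its limit lies within \(C\eps_n\) of \(h_n(d,Z)\), with \(C\) absolute. This limit does not depend on \(n\). Indeed, for two such integers \(n\) and \(n'\), applying \eqref{eq:copies} with \(L=n'\) and with \(L=n\) shows that both limits equal \(\lim_jh_{2^jnn'}(d,Z)\).

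Call the common value \(h(d,Z)\). For a fixed kernel and degree, \(\eps_n\to0\), so the whole sequence converges to \(h(d,Z)\). If \(\delta_n>c_2/2\), the stated bound holds because both entropies lie in \([0,\ell]\).
\end{proof}

\section{From the Tree to the Block Model}\label{sec:ring}

The previous section lets us compute the entropy of an SBM in any sufficiently large layered model with the same kernel. We now choose the ring. In this section, \(C\) denotes an absolute constant.

\subsection{The Ring with One Revealed Layer}

For \(L\ge3\), the \emph{ring} is the layered model with \(w(1)=w(-1)=L/2\) and \(w=0\) elsewhere. Its data are \(Y^\circ:=(G,\sigma_{V_0})\). Let \(m_u^\circ\) be the posterior of \(\sigma_u\) given \(Y^\circ\). Let \(\kappa_{uv}^\circ\) be the conditional expectation of \(K_{uv}\) given all of \(Y^\circ\) except \(G_{uv}\).

\begin{lem}\label{lem:ring}
Fix a kernel, \(d\ge1\), and \(L\ge3\). As \(n\to\infty\) along multiples of \(L\), the following hold uniformly over side channels and over \(u\ne v\).
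\begin{enumerate}
\item \(\big|\frac1nH(\sigma\mid Y^\circ,Z)-h(d,Z)\big|\le\frac{\log q}L+o(1)\).
\item \(\ee\|m_u^\circ\|_\infty\ge p_T(d/2)-o(1)\).
\item \(\ee\,\phi(\kappa_{uv}^\circ)\ge J_T(d/2)-o(1)\).
\end{enumerate}
\end{lem}

\begin{proof}
Revealing \(\sigma_{V_0}\) changes the entropy by at most \(N\log q\). Statement (1) therefore follows from Proposition~\ref{prop:invariance} and Theorem~\ref{thm:finite}.

Let \(u\in V_i\) and \(v\in V_j\), where \(0\le i,j<L\). For \(1\le k<L\), call the neighbors in \(V_{k-1}\) of a vertex of \(V_k\) its children. Explore the descendants of \(u\) and \(v\) down to \(V_0\), without looking at \(G_{uv}\).

Consider an explored vertex with label \(x\). Each unexplored vertex of the next layer is a child with label \(y\) with probability \((1+o(1))\,dM(x,y)/(2N)\). The number of explored vertices is bounded in probability, so with probability tending to one no vertex is reached twice. The two labeled explorations thus converge in total variation to independent broadcast processes with \(\mathrm{Poisson}(d/2)\) offspring, of depths \(i\) and \(j\).

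Their boundaries lie in \(V_0\), where the labels are known. Given only the two explored trees and their boundary labels, the conditional law of \((\sigma_u,\sigma_v)\) therefore converges in distribution to \(X_i\otimes X_j'\), computed at degree \(d/2\). By Jensen's inequality,
\[\ee\|m_u^\circ\|_\infty\ge\ee\|X_i\|_\infty-o(1)\quad\text{and}\quad\ee\,\phi(\kappa_{uv}^\circ)\ge\ee\,\phi(X_i^\top KX_j')-o(1).\]
The limits \(X\) and \(X'\) are conditional expectations of \(X_i\) and \(X_j'\), so a second use of Jensen's inequality gives (2) and (3). The bounds are uniform because they depend only on \((i,j)\).
\end{proof}

For the opposite comparison, we recall the local argument of~\cite{MNS15}.

\begin{lem}\label{lem:local}
Fix a kernel, \(d>0\), and \(k\ge1\). In the SBM, reveal \(G\) and the labels of all vertices at distance at least \(k\) from \(\{1,2\}\). Then the conditional law of \((\sigma_1,\sigma_2)\) converges in distribution to \(X_k\otimes X_k'\). In particular, \(\limsup_nJ_G(n,d)\le J_T(d)\).
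\end{lem}

\begin{proof}
The labeled depth-\(k\) neighborhoods of \(1\) and \(2\) converge in total variation to two independent broadcast processes. By Bayes' rule, the posterior weight of an assignment of the hidden labels is its weight in these two trees, multiplied by a factor for the absent edges. The number of hidden labels is bounded in probability, and the label frequencies converge to \(\pi\). So the absent edges at a hidden vertex with label \(x\) contribute \(\exp(-d(K\pi)(x))+o(1)=e^{-d}+o(1)\), whatever \(x\) is. These factors cancel on normalization. The last claim follows from Jensen's inequality on letting \(k\to\infty\).
\end{proof}

\subsection{Link Information and the Thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Let \(1\le d_1<d_2\). In both the SBM and the ring, the link information of a pair is nondecreasing in the degree, since a smaller degree can be simulated by deleting edges. Integrating Lemma~\ref{lem:edge} over the degree gives, for \(n\ge2d_2\Lambda\),
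\begin{equation}\label{eq:slope-n}
\frac{n-1}n\big(I_0-J_G(n,d_2)\big)\le\frac{2(h_n(d_1)-h_n(d_2))}{d_2-d_1}\le I_0-J_G(n,d_1)+\frac{2d_2\Lambda}n.
\end{equation}

In the ring, \(\sum_{u<v}a_{uv}=dn/2\). The same integration and Lemma~\ref{lem:ring}(3) show that \(\frac1nH(\sigma\mid Y^\circ)\) decreases between degrees \(d_1\) and \(d_2\) by at most
\[\frac{d_2-d_1}2\big(I_0-J_T(d_1/2)\big)+o(1).\]
Let \(n\to\infty\) and then \(L\to\infty\), using Lemma~\ref{lem:ring}(1). This gives the upper bound in
\begin{equation}\label{eq:slope}
I_0-J_T(d_2)\le\frac{2(h(d_1)-h(d_2))}{d_2-d_1}\le I_0-J_T(d_1/2).
\end{equation}
The lower bound follows from \eqref{eq:slope-n} and Lemma~\ref{lem:local}.

Now fix \(n\ge4d\Lambda\). If \(d-\gamma\le2\), the tree of degree \((d-\gamma)/2\) is finite, so \(J_T((d-\gamma)/2)=0\) and the lower bound of the theorem is immediate. Otherwise take \((d_1,d_2)=(d-\gamma,d)\). By Theorem~\ref{thm:finite}, the middle terms of \eqref{eq:slope-n} and \eqref{eq:slope} differ by at most \(C\eps_n/\gamma\). Hence
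\[J_G(n,d)\ge J_T\Big(\frac{d-\gamma}2\Big)-\frac{C\eps_n}\gamma-\frac{\log\Lambda}n.\]
Similarly, \((d_1,d_2)=(d,d+\gamma)\) gives
\[J_G(n,d)\le J_T(d+\gamma)+\frac{C\eps_n}\gamma+\frac{4d\Lambda}n.\]
In both displays, the last term is at most \(C\eps_n\).
\end{proof}

\begin{lem}\label{lem:positive}
Reconstruction is possible at degree \(d\) if and only if \(J_T(d)>0\).
\end{lem}

\begin{proof}
If \(X=\pi\) almost surely, then \(J_T(d)=0\). Conversely, suppose that \(J_T(d)=0\). Since \(\phi\) is strictly convex and \(\ee[X^\top KX']=1\), we have \((X-\pi)^\top K(X'-\pi)=0\) almost surely. Put \(f:=X-\pi\), and let \(U\) be the linear span of the support of \(f\). Then \(g^\top Kg'=0\) for all \(g,g'\in U\).

By Bayes' rule,
\begin{equation}\label{eq:bp}
X_{k+1}(x)\propto\pi(x)\prod_c(KX_k^{(c)})(x),
\end{equation}
where \(c\) ranges over the children of the root and the \(X_k^{(c)}\) are independent copies of \(X_k\). With positive probability the root has exactly one child, and then \(X-\pi=\operatorname{diag}(\pi)K(X^{(1)}-\pi)\). Hence \(\operatorname{diag}(\pi)Kf\in U\) almost surely, and
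\[\sum_x\pi(x)(Kf)(x)^2=f^\top K\operatorname{diag}(\pi)Kf=0.\]
Thus \(KX=\one\) almost surely. Letting \(k\to\infty\) in \eqref{eq:bp} gives \(X=\pi\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Suppose that \(d<d_T\). By Lemma~\ref{lem:local} and Jensen's inequality, the law of \((\sigma_1,\sigma_2)\) given \(G\) converges to \(\pi\otimes\pi\) in expected total variation. Expanding the square shows that, for any set \(S=S(G)\) and any \(x\),
\[\ee\Big(\frac1n\sum_{v\in S}\big(\one\{\sigma_v=x\}-\pi(x)\big)\Big)^2\to0.\]
So \(c_x(S)\to0\) in probability, and weak recovery is impossible. This proves \(d_T\le d_G\).

Suppose that \(d>2d_T\). By Theorem~\ref{thm:link} and Lemma~\ref{lem:positive}, there is \(c>0\) such that \(J_G(n,d)\ge c\) for all large \(n\). For \(v\ne1\), put \(\kappa_v:=\ee[K_{1v}\mid G]\). Since \(\phi(t)\le t(t-1)\) and \(\ee\kappa_v=1\),
\[c\le\ee\,\phi(\kappa_v)\le\ee(\kappa_v-1)^2\le\Lambda\,\ee|\kappa_v-1|=2\Lambda\,\ee(\kappa_v-1)_+.\]
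Let \(S:=\{v\ne1:\kappa_v>1\}\). The label frequencies converge to \(\pi\), so
\[\frac c{2\Lambda}-o(1)\le\ee\,\frac1n\sum_{v\in S}(K_{1v}-1)=\ee\sum_xK(\sigma_1,x)c_x(S)+o(1).\]
Hence \(\ee\max_x|c_x(S)|\) is bounded away from zero. Give \(S\) one label and its complement another. Since \(\sum_xc_x(S)=0\), this labeling has overlap
\[\max_{x\ne y}\big(c_x(S)-c_y(S)\big)\ge\max_x|c_x(S)|.\]
The overlap is at most one, so weak recovery is possible. This proves \(d_G\le2d_T\).

For the Potts kernel with \(q=2\), both thresholds equal \(1/\lambda^2\)~\cite{EKPS00,Mas14,MNS15,MNS18}. Proper colorings are the Potts kernel with \(\lambda=-1/(q-1)\). By~\cite[Theorem 1]{BMNN16}, weak recovery for a Potts kernel is impossible when \(d\lambda^2<2\log(q-1)/(q-1)\). For colorings, this gives
\[d_G\ge2(q-1)\log(q-1).\]

To bound \(d_T\), we use the standard freezing argument~\cite{MP03,Sly09}. Call every boundary vertex forced. Call any other vertex forced if each color other than its own appears on a forced child. The boundary determines the color of a forced vertex. The probability \(f_k\) that the root is forced at depth \(k\) satisfies \(f_0=1\) and
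\[f_{k+1}=\big(1-e^{-df_k/(q-1)}\big)^{q-1}\ge1-qe^{-df_k/(q-1)}.\]
Fix \(\beta\in(0,1/3)\), and take \(d=(1+3\beta)(q-1)\log q\). If \(f_k\ge1-\beta\), then \(f_{k+1}\ge1-q^{-\beta}\), which is at least \(1-\beta\) for large \(q\). Thus reconstruction is possible, and \(d_T\le(1+o(1))q\log q\). Together with \(d_G\le2d_T\), this shows that \(d_G/d_T\to2\).
\end{proof}

\subsection{Reconstruction Accuracy}

Entropy comparisons give access to the entropy of one-bit observations of a label. The next lemma shows that these determine the Bayes-optimal accuracy, whatever the size of the alphabet.

\begin{lem}\label{lem:moments}
For each \(n\), let \(m\) and \(\tilde m\) be random probability vectors on \([q]\), where \(q=q_n\) is arbitrary. Suppose that
\[\sup_{f\in[0,1]^q}\big|\ee H_2(m^\top f)-\ee H_2(\tilde m^\top f)\big|\to0.\]
Then \(\ee\|m\|_\infty-\ee\|\tilde m\|_\infty\to0\).
\end{lem}

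\begin{proof}
Let \(\mathcal C\) be the set of continuous functions \(g\) on \([-1,1]\) such that
\[\sup_{f\in[-1,1]^q}\big|\ee g(m^\top f)-\ee g(\tilde m^\top f)\big|\to0.\]
This is a linear space closed under uniform limits. It contains \(z\mapsto H_2(1/3+tz)\) for \(|t|\le1/4\). Taking difference quotients of order \(j\) at \(t=0\), it contains \(H_2^{(j)}(1/3)z^j\). Now \(H_2'(1/3)=\log2\), and for \(j\ge2\),
\[H_2^{(j)}(1/3)=-(j-2)!\,\big((-1)^j3^{j-1}+(3/2)^{j-1}\big)\ne0.\]
So \(\mathcal C\) contains every monomial. By polarization, for each fixed \(j\),
\begin{equation}\label{eq:mixed}
\sup_{f_1,\dots,f_j\in[-1,1]^q}\Big|\ee\prod_{i=1}^jm^\top f_i-\ee\prod_{i=1}^j\tilde m^\top f_i\Big|\to0.
\end{equation}

Fix \(k\ge2\). Let \(f_1,\dots,f_{k-1}\) be independent uniform vectors in \(\{-1,1\}^q\), and let \(f_k\) be their coordinatewise product. The mean of \(f_1(x_1)\cdots f_k(x_k)\) is one if \(x_1=\dots=x_k\) and zero otherwise. Hence, for any fixed probability vector \(\nu\), the mean of \(\prod_{i\le k}\nu^\top f_i\) is \(\|\nu\|_k^k\).

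Averaging \eqref{eq:mixed} over independent families of this kind shows that every fixed moment of \(\|m\|_k^k\) differs from that of \(\|\tilde m\|_k^k\) by \(o(1)\). Approximating \(z^{1/k}\) uniformly by polynomials on \([0,1]\), we get \(\ee\|m\|_k-\ee\|\tilde m\|_k\to0\). Finally, every probability vector satisfies
\[\|\nu\|_\infty\le\|\nu\|_k\le\|\nu\|_\infty^{1-1/k}\le\|\nu\|_\infty+1/k.\]
Letting \(k\to\infty\) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:accuracy}]
For each \(n\), keep the kernel and the degree fixed and apply Lemma~\ref{lem:ring}. Choose first the number of layers and then the number of vertices \(n'\) so large that the error in (1) is at most \(\eps_n\) and the error in (2) is at most \(1/n\). By Theorem~\ref{thm:finite}, every side channel then satisfies
\begin{equation}\label{eq:match}
\Big|\frac1nH(\sigma\mid G,Z)-\frac1{n'}H(\sigma\mid Y^\circ,Z)\Big|\le C\eps_n.
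\end{equation}
Here the first term refers to the SBM on \(n\) vertices, and the second to the ring on \(n'\) vertices.

Draw \(t\) uniformly from \([0,\theta]\), and reveal labels at rate \(t\) in both models. Let \(m\) and \(\tilde m\) be the resulting posteriors of a uniformly chosen vertex in the SBM and in the ring. More information can only increase the accuracy, so
\begin{equation}\label{eq:ends}
p_G(n,d,\theta)\ge\ee\|m\|_\infty\quad\text{and}\quad\ee\|\tilde m\|_\infty\ge p_T(d/2)-1/n.
\end{equation}

Fix \(f\in[0,1]^q\), and consider the experiment with constant design and outcomes \(O_u\sim\mathrm{Bernoulli}(f(\sigma_u))\). Let \(s\in(0,1]\), and let \(S\) contain each vertex independently with probability \(\bar s=1-e^{-s}\). In the SBM, for each value of \(t\),
\[\frac1nH(O_S\mid Y_t,S)=\frac1nH(\sigma\mid Y_t)-\frac1nH(\sigma\mid Y_t,S,O_S)+\bar s\sum_x\pi(x)H_2(f(x)).\]
The same identity holds in the ring, with \(n'\) in place of \(n\). The two conditional entropies on the right involve side channels with \(q+1\) and \(3(q+1)\le6q\) outputs. By \eqref{eq:match}, the left sides in the two models differ by at most \(C\eps_n\).

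Apply \eqref{eq:tc} in each model, average over \(t\) using \eqref{eq:eta}, and divide by \(\bar s\ge s/2\). This gives
\[\big|\ee H_2(m^\top f)-\ee H_2(\tilde m^\top f)\big|\le C\Big(\frac{\eps_n}s+\frac{s\log q}\theta\Big).\]
Take \(s=\sqrt{\eps_n\theta/\log q}\), which is at most one for large \(n\). The right side becomes \(2C\sqrt{\eps_n\log q/\theta}\). It does not depend on \(f\), and it tends to zero by Assumption~\ref{assump}. Lemma~\ref{lem:moments} and \eqref{eq:ends} complete the proof.
\end{proof}

\end{document}
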